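\documentclass[a4paper, 12pt]{article}
\usepackage{enumerate, theorem}
\usepackage{amsmath, amsfonts, amssymb}
\usepackage[height=22.5cm, width=15cm]{geometry}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\G{{\mathbb G}}
\def\X{{\mathcal X}}
\def\cC{{\mathcal C}}
\def\cO{{\mathcal O}}
\def\db{\bar\partial}

\newcommand{\parag}[1]{\paragraph{\sc{#1.}} }
\newcommand{\fin}{\hfill$\blacksquare$}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\begin{document}

\title{Semi-continuity of the algebraic dimension\\ without K\"ahler hypothesis.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

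\tableofcontents

\parag{Abstract}
In a family of compact complex manifolds with first Betti number zero, the algebraic dimension of every fibre is at least that of the very general fibre. No metric or $\partial\db$-hypothesis is needed. The same conclusion holds, for any first Betti number, as soon as one fibre is K\"ahler. In an arbitrary family over a disc, the algebraic dimension can drop only at a fibre which carries a pseudo-effective limit of flat line bundles with non-zero curvature. For first Betti number one, the drops form a discrete set, and they can go from $n-1$ to $0$ in every dimension $n\geq2$.\\

AMS Classification 2020: 32G05, 32J10, 32J18, 32A20.

\newpage

\section{Statement of results.}

A {\bf family} will be a proper holomorphic submersion $\pi:\X\to S$ onto a connected complex manifold, with connected fibres $X_s$ of dimension $n\geq2$. We write $b_1$ for the first Betti number of the fibres, $a(X)$ for the algebraic dimension of $X$, and $q(X)$ for the dimension of its space of {\it closed} holomorphic $1$-forms. The letter $D$ denotes a disc centred at $0$, and $D^*=D\setminus\{0\}$. Discrete subsets are understood to be closed.

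Developing the method of Popovici [P.13], Barlet [B.15] proved that
$$a(X_0)\geq\inf_{t\in D^*}a(X_t)$$
when the fibres over $D^*$ are K\"ahler and either $h^{0,1}(X_t)$ is constant or $X_0$ is strongly Gauduchon. In the published version of that paper, the K\"ahler hypothesis is weakened to the $\partial\db$-lemma in the first case and removed in the second. The strongest result we know is due to Rao [R.26, Theorem 1.3]: if all fibres over $D$ but one satisfy the $\partial\db$-lemma, then $a(X_t)$ equals its minimum outside a countable set. Statements of this kind had been proposed in [P.10], [B.17] and [P.19]; see also [R-T.21]. In the opposite direction, Fujiki and Pontecorvo [F-P.10] found families of surfaces, with $b_1=1$, in which the algebraic dimension drops at the central fibre.

We show that the question is governed by the first cohomology group.

\begin{thm}\label{first}
Let $\pi:\X\to S$ be a family satisfying one of the following conditions.
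\begin{enumerate}[i)]
\item $b_1=0$.
\item One fibre satisfies $2h^{0,1}=b_1$; for instance, one fibre is K\"ahler or satisfies the $\partial\db$-lemma.
\item $2q(X_s)=b_1$ for all $s$ in some non-empty open subset of $S$.
\end{enumerate}
Then $a(X_s)=\min_{u\in S}a(X_u)$ outside a countable union of locally closed complex submanifolds of positive codimension. In particular, when $S=D$, if $a(X_t)\geq a$ for uncountably many $t$, then $a(X_t)\geq a$ for every $t$.
\end{thm}

The next theorem has no hypothesis. A line bundle is called {\bf flat} if it is defined by a character of the fundamental group with values in $\C^*$, not necessarily unitary.

\begin{thm}\label{second}
Let $\pi:\X\to D$ be any family. After shrinking $D$ around $0$, at least one of the following holds.
\begin{enumerate}[a)]
\item Every irreducible component of the space $\cC_{n-1}(\pi)$ of relative divisors is proper over $D$, and $a(X_t)=\min_{u\in D}a(X_u)$ for all but countably many $t$.
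\item There is a topologically trivial holomorphic line bundle on $\X$ which is flat on $X_t$ for each $t\neq0$, and whose restriction to $X_0$ has a singular hermitian metric with positive, non-zero curvature current.
\end{enumerate}
\end{thm}

The third theorem applies to families where drops do occur. We shall see that $q(X_t)$ is constant outside a discrete subset $J$ of $D$, on which it is larger.

\begin{thm}\label{third}
Let $\pi:\X\to D$ be a family. Assume that, for uncountably many $t$, all closed holomorphic $1$-forms on $X_t$ are pulled back from a complex torus. Then $a(X_t)$ is equal to a constant $a$ outside a countable set, and the set $\{t: a(X_t)<a\}$ has no accumulation point in $D\setminus J$.

The hypothesis always holds if $b_1\leq2$. If $b_1\leq1$, then moreover $J=\emptyset$.
\end{thm}

\begin{prop}\label{example}
For every $n\geq2$ there is a family of $n$-dimensional manifolds over $D$, with fundamental group $\Z$, such that $a(X_t)=n-1$ for $t\neq0$ and $a(X_0)=0$.
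\end{prop}

\parag{Some remarks}
\begin{enumerate}
\item Case ii) of Theorem \ref{first} contains the first theorem of [B.15] and Rao's semi-continuity theorem. It also contains Rao's result [R.26, Theorem 1.5] that all fibres are Moishezon when uncountably many are. So the value $n$ never drops, and the drop in Proposition \ref{example} is the largest possible. The current in Theorem \ref{second} b) is $d$-exact and cannot exist on a strongly Gauduchon manifold; this recovers the second theorem of [B.15].
\item The proofs in [P.13], [B.15] and [R.26] bound the volume of a divisor in terms of its homology class, as do the later mass estimates of [Li.26] and [L-S.26]. In case i) no such bound need exist. For example, if $b_1=b_2=0$, as for Calabi--Eckmann manifolds, every divisor is homologous to zero. A fibre of positive algebraic dimension is then neither strongly Gauduchon nor a $\partial\db$-manifold, and the earlier theorems do not apply near it.
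\item We compare the volume with the real part of a {\it holomorphic} function on $\cC_{n-1}(\pi)$, an integral of Abel--Jacobi type. The values of this function fill out a curve over $D$, possibly with infinitely many sheets. The divisor classes of a fibre form a finitely generated group, and this is enough to control the curve. Pluriharmonicity of the Gauduchon volume along the fibres of $\cC_{n-1}(\pi)\to D$ was used in [B.17].
\item Two points are left open. We do not know whether the conclusion of Theorem \ref{third} holds for every family; the first case not covered is $b_1=3$, $q=1$. And for $\dim S>1$ we do not prove that the submanifolds in Theorem \ref{first} have analytic closures, even locally on $S$.
\end{enumerate}

\section{Divisors and algebraic dimension.}

\subsection{Absolute case.}

Let $X$ be a compact connected complex manifold of dimension $n$. A {\bf Gauduchon form} on $X$ is a positive definite $\partial\db$-closed $(n-1,n-1)$-form. Such forms always exist [G.77].

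For $k\geq1$, we have $a(X)\geq k$ if and only if some effective divisor $Z\neq0$ satisfies
\begin{equation}\label{growth}
h^0(X,\cO(mZ))\geq\binom{m+k}{k}\qquad\text{for all } m\geq1.
\end{equation}
Indeed, given $k$ algebraically independent meromorphic functions, choose $Z$ bounding their poles and count monomials. Conversely, \eqref{growth} forces the Iitaka dimension of $Z$, which is at most $a(X)$, to be at least $k$ [U.75, Theorem 8.1].

Let $N(X)$ be the quotient of $\Div(X)$ by the subgroup generated by the differences $Z_s-Z_{s'}$, where $(Z_s)$ is an analytic family of effective divisors parametrized by a compact connected Riemann surface. Volumes are computed with a fixed hermitian metric.

\begin{lemma}\label{count}
The group $N(X)$ is finitely generated. There are constants $C,r$ such that the effective divisors of volume at most $R$ lie in at most $C(1+R)^r$ classes of $N(X)$.
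\end{lemma}

\parag{Proof} On any compact complex manifold, the volume of an effective divisor is comparable to the norm of its class in the finite-dimensional Bott--Chern group $H^{1,1}_{BC}$. For one inequality, integrate a Gauduchon form. For the other, integrate a basis of the dual Aeppli group [S.07]. Consequently, pulling back by a fixed surjective map multiplies volumes of effective divisors by at most a constant.

Choose a modification $\mu:X'\to X$ with $X'$ smooth and an algebraic reduction $\rho:X'\to Y$. Here $Y$ is a projective manifold of dimension $a=a(X)$ and $\rho$ is surjective with connected fibres [U.75]. Let $Y^0$ be a dense Zariski open set over which $\rho$ is a submersion. Only finitely many prime divisors of $X'$ dominate $Y$, by [F-F.79] and [C.82], and only finitely many are mapped into $Y\setminus Y^0$. Call all these $E_1,\dots,E_l$. Any other prime divisor $P$ is mapped onto a prime divisor of $Y$, and $\rho^*(\rho(P))-P$ is a combination of the $E_i$ with non-negative coefficients. Hence the homomorphism
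$$\Z^l\oplus\Div(Y)\longrightarrow\Div(X),\qquad (m,G)\longmapsto\mu_*\Big(\sum m_iE_i+\rho^*G\Big)$$
is onto. The operation $\mu_*\rho^*$ transforms a family of divisors over a curve into such a family: apply it to the graph. We obtain a surjection $\Z^l\oplus\NS(Y)\to N(X)$, and the first assertion follows.

Let $Z$ be effective of volume at most $R$. Its strict transform $\sum n_iE_i+\sum P_j$ is at most $\mu^*Z$, so it has volume $O(R)$, and $n_i=O(R)$. Let $\omega$ be a K\"ahler form on $Y$ and $\gamma$ a hermitian form on $X'$ with $\gamma\geq\rho^*\omega$. The volumes of the smooth fibres of $\rho$ are bounded below by some $c>0$, by Lelong's inequality. Fubini's theorem gives
$$\int_{P_j}\gamma^{n-1}\geq\int_{P_j}\rho^*\omega^{a-1}\wedge\gamma^{n-a}\geq c\int_{\rho(P_j)}\omega^{a-1}.$$
So $G=\sum\rho(P_j)$ has volume $O(R)$, and its class in $\NS(Y)\otimes\R$ has norm $O(R)$. The divisor $\rho^*G=\sum P_j+\sum m_iE_i$ also has volume $O(R)$, so $m_i=O(R)$. Thus $Z$ is the image of the element $((n_i-m_i)_i,[G])$, of norm $O(R)$, of a finitely generated abelian group. \fin

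\subsection{The relative case.}

For a family $\pi:\X\to S$, let $\cC=\cC_{n-1}(\pi)$ be the reduced complex space of non-zero effective divisors in the fibres, with its projection $p:\cC\to S$. We use the following standard facts [B.75], [B-M.14].
\begin{enumerate}[i)]
\item The space $\cC$ is second countable, and the universal divisor is Cartier in $\cC\times_S\X$.
\item Integrals of smooth forms are continuous on $\cC$. A cycle close to $Z$ is homologous to $Z$ in a prescribed neighbourhood of its support.
\item The map $(p,\vol):\cC\to S\times\R$ is proper (Bishop's theorem).
\end{enumerate}
By Grauert's semi-continuity theorem, the divisors satisfying \eqref{growth} form a closed analytic subset $\cC^k$ of $\cC$. For $k\geq1$ we have
\begin{equation}\label{level}
S_k:=\{s\in S: a(X_s)\geq k\}=p(\cC^k).
\end{equation}

Now let $S=D$, and let $\G$ be one of the groups $\C$ and $\C/i\Z$. The function $\re$ is defined on both.

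\begin{defn}
A {\bf height} is a continuous map $f:\cC\to\G$ such that
\begin{enumerate}[i)]
\item $f(Z+Z')=f(Z)+f(Z')$ for divisors in the same fibre;
\item $f$ is holomorphic along every holomorphic disc in $\cC$;
\item $\re f\geq\vol$ for some hermitian metric on $\X$.
\end{enumerate}
\end{defn}

\begin{defn}
A closed analytic subset $A\subset D\times\G$ of pure dimension $1$, with fibres $A_t\subset\G$, is an {\bf admissible curve} if
\begin{enumerate}[i)]
\item $\re z>0$ on $A$, and the map $(t,\re z):A\to D\times\R$ is proper;
\item for each $t$ there are constants $C_t,r_t$ such that, for all $R\geq0$, the set $A_t$ has at most $C_t(1+R)^{r_t}$ points with $\re z\leq R$.
\end{enumerate}
\end{defn}

An admissible curve has no vertical component. Admissibility is preserved by restriction to a smaller disc, and by passing to a union of irreducible components.

\begin{lemma}\label{curve}
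Let $f$ be a height. Then $(p,f):\cC\to D\times\G$ is proper. There is an admissible curve $A$, each fibre of which generates a finitely generated subgroup of $\G$, such that every irreducible closed analytic subset of $\cC$ is mapped by $(p,f)$ onto a point or onto an irreducible component of $A$.
\end{lemma}

\parag{Proof} The map $(p,\re f)$ is proper by Bishop's theorem, hence so is $(p,f)$. The height is holomorphic on the normalization of each closed analytic subset of $\cC$. By Remmert's theorem the image of such a subset is analytic. On a family of divisors of $X_t$ parametrized by a compact connected Riemann surface, $e^{-2\pi f}$ is holomorphic, so $f$ is constant. Therefore $f$ induces a homomorphism $N(X_t)\to\G$. By Lemma \ref{count}, each fibre of $(p,f)(\cC)$ generates a finitely generated group and satisfies the required polynomial bound. In particular $(p,f)(\cC)$ has dimension at most $1$. Take for $A$ the union of its one-dimensional components. \fin

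\section{Sufficient conditions for the existence of a height.}

In this section $\pi:\X\to D$ is a family, differentiably trivialized as $X\times D$.

\subsection{Closed one-forms.}

Put $V=H^1(X,\C)$. Let $F_t\subset V$ be the space of classes of closed holomorphic $1$-forms on $X_t$. If $\omega,\omega'$ are such forms and $\omega-\bar\omega'=du$, then $\partial\db u=0$, so $u$ is constant. Hence $\dim F_t=q(X_t)$ and $F_t\cap\bar F_t=0$. Moreover, $F_t$ is the kernel of the natural map $V\to H^1(X_t,\cO)$. It follows that
\begin{equation}\label{ineq}
2q(X_t)\leq b_1\leq q(X_t)+h^{0,1}(X_t).
\end{equation}
We denote by $P_t\subset H^1(X,\R)$ the space of real points of $F_t\oplus\bar F_t$.

Let $\mathcal R=R^1\pi_*\cO_\X$. Since $\pi_*\cO_\X\to H^0(X_t,\cO)=\C$ is onto, the long exact sequence of the divisor $X_t$ shows that $\mathcal R$ is torsion-free. So it is a vector bundle, and the same sequence shows that its fibre at $t$ injects into $H^1(X_t,\cO)$. The natural bundle map
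$$\iota:V\otimes\cO_D\longrightarrow\mathcal R$$
therefore has kernel $F_t$ at $t$. Thus $q(X_t)$ is constant outside a discrete set $J$, on which it is larger, and the $F_t$ form a holomorphic subbundle over $D\setminus J$.

Write $\cO_0$ for the local ring of $D$ at $0$. Let $I$ be the saturation of $\iota(V\otimes\cO_0)$ in the stalk $\mathcal R_0$, and let $I(0)\subset H^1(X_0,\cO)$ be its space of values at $0$.

\subsection{Construction of heights.}

Let $\mathcal N$ be the space of real $\partial\db$-closed $(n-1,n-1)$-forms on $X_0$. For $\Omega\in\mathcal N$, the form $\psi_\Omega=2i\partial\Omega$ is closed of type $(n,n-1)$, and $\im\psi_\Omega=d\Omega$. So it has a real class $\lambda_\Omega\in H^{2n-1}(X,\R)$.

\begin{lemma}\label{construction}
Let $\Omega$ be a Gauduchon form on $X_0$. Suppose that there is an $\cO_0$-linear map $u:I\to\cO_0$ such that
\begin{enumerate}[i)]
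\item $u(b)(0)=\int_{X_0}\psi_\Omega\wedge b(0)$ for all $b\in I$;
\item the germ $u(\iota(e))$ is constant for all $e\in V$.
\end{enumerate}
If $\lambda_\Omega$ is integral, there is a height with values in $\C/i\Z$ over a smaller disc centred at $0$. If $\lambda_\Omega=0$, there is one with values in $\C$.
\end{lemma}

\parag{Proof} We shrink $D$ whenever necessary.

{\it Step 1: extension of $\psi_\Omega$.} An element of $\mathcal K=(R^{n-1}\pi_*K_\X)_0$ is represented by a $\db$-closed form $\Psi=dt\wedge\psi$, where $\psi$ has type $(n,n-1)$ on $\X$. Since $h^n(X_t,K_{X_t})=1$ for all $t$, the sheaf $R^n\pi_*K_\X$ is locally free. Hence the restriction map
$$\mathcal K\longrightarrow H^{n-1}(X_0,K_{X_0}),\qquad \Psi\longmapsto[\psi|_{X_0}],$$
is onto. The formula $\langle\Psi,b\rangle(t)=\int_{X_t}\psi\wedge b$ defines an $\cO_0$-bilinear pairing $\mathcal K\times\mathcal R_0\to\cO_0$, whose value at $0$ is Serre's pairing.

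As $I$ is saturated, it has a basis $(b_j)$ whose values at $0$ are linearly independent in $H^1(X_0,\cO)$. By Serre duality there are $\Psi_j\in\mathcal K$ such that the matrix $\langle\Psi_j,b_k\rangle$ is invertible at $0$, and we may arrange that it is the identity. Take any $\Psi'$ restricting to $[\psi_\Omega]$, and put
$$\Psi=\Psi'+\sum_j\big(u(b_j)-\langle\Psi',b_j\rangle\big)\Psi_j .$$
The coefficients in the sum vanish at $0$ by i). So $\Psi=dt\wedge\psi$ restricts to $[\psi_\Omega]$, and $\langle\Psi,\cdot\rangle=u$ on $I$. Adding a $\db$-exact form to $\psi$, we obtain $\psi|_{X_0}=\psi_\Omega$. For $e\in V$, the function $\int_{X_t}\psi\wedge e=u(\iota(e))(t)$ is constant by ii). Thus the closed form $\psi|_{X_t}$ has class $\lambda_\Omega$ for every $t$.

{\it Step 2: a primitive.} Choose a real closed form $\Lambda$ on $\X$ of class $\lambda_\Omega$, with $\Lambda=0$ if $\lambda_\Omega=0$. We claim that there is a smooth complex $(2n-2)$-form $\Phi$ on $\X$ with
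\begin{equation}\label{primitive}
d\Phi+\Lambda\equiv\psi\pmod{dt}.
\end{equation}
Indeed, modulo $dt$ write $\psi-\Lambda=\alpha_t+d\bar t\wedge\beta_t$, with $\alpha_t,\beta_t$ forms on $X$. Since $dt\wedge d\psi=0$, we have $\partial\alpha_t/\partial\bar t=d_X\beta_t$. Each $\alpha_t$ is exact, and the Green operator of a fixed metric on $X$ gives a primitive smooth in $t$. Subtracting its differential, we may assume $\alpha_t=0$. Then $\beta_t=\sum c_j(t)h_j+d_X\gamma_t$, with fixed harmonic forms $h_j$. Solve $\partial C_j/\partial\bar t=c_j$ and take $\Phi=\sum C_jh_j-d\bar t\wedge\gamma_t$. This proves the claim.

On $X_0$ we have $d\Phi=i\,d\Omega+(\re\psi_\Omega-\Lambda)=d(i\Omega+\Xi)$ for some real form $\Xi$. Subtracting from $\Phi$ a closed form pulled back from $X_0$, we may assume that $\im\Phi|_{X_0}=\Omega$. Then the $(n-1,n-1)$-part of $\im\Phi$ is positive definite on the fibres near $0$. So $\int_Z\im\Phi\geq\vol(Z)$ on $\cC$, for a suitable metric.

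{\it Step 3: the height.} If $\Lambda=0$, put $\chi=0$. Otherwise $\Lambda$ has integral periods, and $\partial c\mapsto\int_c\Lambda$ is a homomorphism to $\R/\Z$, defined on boundaries of compactly supported integral currents of dimension $2n-1$. As $\R/\Z$ is divisible, it extends to a homomorphism $\chi$ on all integral $(2n-2)$-cycles. This is a differential character in the sense of [Ch-S.85]. Define
$$f(Z)=-i\Big(\int_Z\Phi+\chi(Z)\Big),$$
with values in $\C$ or $\C/i\Z$ respectively. It is additive, and $\re f(Z)=\int_Z\im\Phi\geq\vol(Z)$.

The support of a given $Z_0\in\cC$ has real dimension $2n-2$, so $\Lambda=d\Lambda'$ on a neighbourhood of it. For $Z$ near $Z_0$, we get $f(Z)=\text{const}-i\int_Z\Phi'$ with $\Phi'=\Phi+\Lambda'$. Hence $f$ is continuous. Let $(Z_s)$ be a holomorphic disc in $\cC$ near $Z_0$, and let $\mathcal Z$ be its graph, a cycle of dimension $n$. On $\mathcal Z$ we have $dt\wedge ds=0$, and also $\psi\wedge ds=0$ for reasons of type. So $d\Phi'\wedge ds=0$ on $\mathcal Z$ by \eqref{primitive}. For every test function $\eta(s)$, Stokes' formula gives
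$$\int\Big(\int_{Z_s}\Phi'\Big)\,d\eta\wedge ds=\int_{\mathcal Z}d(\eta\,\Phi'\wedge ds)=0.$$
Thus $f(Z_s)$ is holomorphic in $s$. \fin

\medskip

In the next two proofs we use the duality between Bott--Chern and Aeppli cohomology [S.07] in the following form: a $(1,1)$-current on $X_0$ which vanishes on $\mathcal N$ is $\partial\db$-exact.

\begin{prop}\label{rational}
Suppose that, for $t$ near $0$, the space $P_t$ is a fixed subspace $P$ defined over $\Q$. Then there is a height with values in $\C/i\Z$ near $0$. If $P=H^1(X,\R)$, there is one with values in $\C$.
\end{prop}

\parag{Proof} For $\Omega\in\mathcal N$, the class $\lambda_\Omega$ annihilates $F_0$ for reasons of type. Being real, it lies in $P^\perp$. We claim that $\Omega\mapsto\lambda_\Omega$ maps $\mathcal N$ onto $P^\perp$. Let $e$ be a real closed $1$-form annihilated by all $\lambda_\Omega$, and put $\beta=e^{0,1}$. Then $\int\Omega\wedge\partial\beta=0$ for all $\Omega\in\mathcal N$, so $\partial\beta=\partial\db v$ for a smooth function $v$. The $(0,1)$-form $\beta-\db v$ is closed. Its class lies in $\bar F_0$ and has the same image as $[e]$ in $H^1(X_0,\cO)$. Hence $[e]\in F_0+\bar F_0$, that is, $[e]\in P$. This proves the claim.

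The Gauduchon forms are a non-empty open cone in $\mathcal N$, and $P^\perp$ is defined over $\Q$. So some Gauduchon form has $\lambda_\Omega$ integral. If $P=H^1(X,\R)$, this class is zero.

Since $2q(X_t)=\dim P$, the map $\iota$ has constant rank near $0$. So $I=\iota(V\otimes\cO_0)$ is the quotient of $V\otimes\cO_0$ by the subbundle with fibres $F_t$. The constant linear form $\lambda_\Omega$ annihilates every $F_t$. It therefore induces a map $u:I\to\cO_0$ satisfying the conditions of Lemma \ref{construction}. \fin

\begin{prop}\label{alternative}
After shrinking $D$ around $0$, either there is a height with values in $\C$, or assertion b) of Theorem \ref{second} holds.
\end{prop}

\parag{Proof} We use the Hahn--Banach method of [H-L.83] and [La.99]. Put
$$\mathcal N_0=\Big\{\Omega\in\mathcal N:\ \int_{X_0}\partial\Omega\wedge\beta=0\ \text{ for all }\beta\in I(0)\Big\}.$$
If $\mathcal N_0$ contains a Gauduchon form $\Omega$, then $\lambda_\Omega=0$ and Lemma \ref{construction} applies with $u=0$.

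Otherwise $\mathcal N_0$ misses the open convex cone of positive definite $(n-1,n-1)$-forms. So there is a positive $(1,1)$-current $T\neq0$ which vanishes on $\mathcal N_0$. As $I(0)$ is a finite-dimensional complex vector space, there is $b\in I$ such that
$$T(\Omega)=\re\int_{X_0}\partial\Omega\wedge b(0)\qquad\text{for all }\Omega\in\mathcal N.$$
Represent $b$ by a $\db$-closed $(0,1)$-form on $\X$, again denoted by $b$, with restriction $\beta$ to $X_0$. Then $T+\re\partial\beta$ vanishes on $\mathcal N$. Hence $T=-\re\partial\beta+i\partial\db\varphi$ for a real distribution $\varphi$, which is quasi-plurisubharmonic because $T\geq0$.

Give the trivial smooth line bundle on $\X$ the holomorphic structure $\db+\frac i2b$. On $X_0$, the constant metric has curvature form $-\re\partial\beta$, so the metric $e^{-\varphi}$ has curvature $T$. Finally, $t^mb\in\iota(V\otimes\cO_0)$ for some $m$. So for small $t\neq0$ the class $\frac i2b(t)$ comes from $H^1(X,\C)$, and the bundle is flat on $X_t$. \fin

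\section{Two results on admissible curves.}

\subsection{Omitted values.}

In this subsection, the points of $A_t$ are counted with the local degree of $A\to D$. This degree is $1$ except over countably many $t$. The first part of the next proposition is a variant of Lelong's results on growth with parameters, see [Le-G.86].

\begin{prop}\label{omitted}
Let $A\subset D\times\G$ be a non-empty admissible curve.
\begin{enumerate}[i)]
\item There is $r$ such that the number of points of $A_t$ with $\re z\leq R$ is $O((1+R)^r)$, uniformly for $t$ in any compact subset of $D$.
\item The set $\{t\in D: A_t=\emptyset\}$ is discrete.
\end{enumerate}
\end{prop}

\parag{Proof} i) Put
$$N(t,u)=\sum_{z\in A_t}\max(u-\re z,0).$$
If $R\notin\re A_{t_0}$, then $A\cap\{\re z<R\}$ is a finite branched covering of a neighbourhood of $t_0$. Hence $N(t,\re\zeta)$ is continuous and plurisubharmonic on $D\times\C$. Also $N(t,0)=0$.

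The closed sets $\{t: N(t,u)\leq j(1+u)^j\text{ for all }u\geq0\}$, $j\geq1$, cover $D$ up to a countable set. By Baire's theorem one of them, say for $j=r$, has an interior point. Identify $D$ with the unit disc so that this set contains $\{|t|\leq\rho_0\}$. The function $M(x,u)=\max_{|t|=e^x}N(t,u)$ is convex in $(x,u)$, since it is plurisubharmonic in complex variables with real parts $x$ and $u$. Given $\rho\in(\rho_0,1)$, choose $\rho_1\in(\rho,1)$ and write $\log\rho=(1-s)\log\rho_1+s\log\rho_0$ with $0<s<1$. Then
$$M(\log\rho,su)\leq(1-s)M(\log\rho_1,0)+sM(\log\rho_0,u)\leq r(1+u)^r.$$
By the maximum principle, this bounds $N(t,su)$ for $|t|\leq\rho$. The number to be estimated is at most $N(t,R+1)$, and i) follows.

ii) For each integer $k\geq1$ put
$$\sigma_k(t)=\sum_{z\in A_t}e^{-2\pi kz}.$$
By i), the tails of this series are small locally uniformly, so $\sigma_k$ is continuous. We show that it is holomorphic.

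Let $W$ be the normalization of $A$, let $\theta=\re z$, and let $\eta$ be a real test function on $D$. The function $\max(R-\theta,0)^2$ is of class $C^{1,1}$ on $W$, and its product with $\eta^2$ has compact support. Integration by parts and i) give, as $R\to\infty$,
$$2\int_{\{\theta<R\}}\eta^2\,i\partial\theta\wedge\db\theta=\int_W\max(R-\theta,0)^2\,i\partial\db(\eta^2)=O(R^{r+2}).$$
Let $\chi_R=\chi(\theta-R)$, where $\chi$ is smooth, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. By Stokes' formula,
$$\int_W\chi_R\,e^{-2\pi kz}\,\db\eta\wedge dt=-\int_W\eta\,e^{-2\pi kz}\,\db\chi_R\wedge dt .$$
By the Cauchy--Schwarz inequality, the preceding estimate and i), the right side is $O(e^{-2\pi kR}R^{r+1})$. The left side tends to $\int_D\sigma_k\,\db\eta\wedge dt$. So $\db\sigma_k=0$.

Choose $t$ with $A_t\neq\emptyset$. The entire function $\prod_{z\in A_t}(1-ye^{-2\pi z})$ of $y$ has a zero, and it equals $\exp(-\sum_k\sigma_k(t)y^k/k)$ near $y=0$. Hence some $\sigma_k$ is not identically zero. This function vanishes at every point with empty fibre, which proves ii). \fin

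\subsection{Finiteness.}

\begin{prop}\label{finite}
Let $A\subset D\times\C$ be an admissible curve, each fibre of which generates a finitely generated subgroup of $\C$. Then there is a disc $D'$ centred at $0$ such that every irreducible component of $A|_{D'}$ is proper over $D'$.
\end{prop}

\parag{Proof} We may assume $A\neq\emptyset$. A {\bf branch} is a holomorphic function, or a germ, whose graph lies in $A$. Let $M_t$ be the set of germs of branches at $t$, and $H_t$ the additive group of germs that it generates. Call a disc $U$ {\bf regular} if $A|_U$ is a union of graphs of branches defined on $U$. We shall use repeatedly that a holomorphic function with positive real part on a punctured disc extends holomorphically to the centre.

{\it Step 1: general points.} Fix a countable basis $\mathcal U$ of discs in $D$. Let $\Sigma\subset D$ be the union of the following sets:
\begin{enumerate}[i)]
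\item the points over which $A$ is singular or ramified;
\item for $U\in\mathcal U$, the points of $U$ omitted by some irreducible component of $A|_U$;
\item for $U\in\mathcal U$, the zeros of the non-zero integral linear combinations of branches on $U$.
\end{enumerate}
There are only countably many components and branches over each $U$. So $\Sigma$ is countable, by Proposition \ref{omitted}. For $t\notin\Sigma$, evaluation at $t$ is injective on $H_t$. Hence $H_t$ is free of finite rank. We also have:

\medskip
\noindent $(*)$ {\it If $U\in\mathcal U$, $t\in U\setminus\Sigma$, and all elements of $H_t$ extend holomorphically to $U$, then $U$ is regular.}
\medskip

\noindent Indeed, each irreducible component of $A|_U$ meets the fibre over $t$. So it contains the graph of some $g\in M_t$, and it is the graph of the extension of $g$.

{\it Step 2: a local system.} Choose $t_0\notin\Sigma$ and $g_1,\dots,g_k\in M_{t_0}$ generating $H_{t_0}$. Let $W$ be the normalization of the irreducible component of $A\times_D\dots\times_DA$ which contains the graph of $(g_1,\dots,g_k)$. It is a connected Riemann surface with a non-constant map $\tau:W\to D$, and the $g_j$ are holomorphic on $W$ with positive real part. The map $(\tau,\re\sum g_j)$ is proper, and the image of $(\tau,\sum g_j)$ is an admissible curve. By Proposition \ref{omitted}, the set $D\setminus\tau(W)$ is discrete.

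Let $W^\circ$ be the connected open set where $\tau$ is unramified. Call $x\in W^\circ$ {\it good} if $\tau$ identifies a neighbourhood of $x$ with a regular disc on which every branch is an integral combination of the $g_j$. The good points form an open set, which is non-empty by $(*)$. This set is also closed in $W^\circ$. To see this, let $x\in W^\circ$ be a limit of good points, and identify a neighbourhood of $x$ with some $U\in\mathcal U$. It contains a good point over some $t\notin\Sigma$, and $(*)$ shows that $x$ is good. So all points of $W^\circ$ are good.

It follows that each point of $\tau(W)$ has a punctured neighbourhood covered by regular discs. The monodromy of the branches around that point has finite order, dividing the ramification index of $\tau$ at any point above it.

Shrink $D$ so that $D^*\subset\tau(W)$. The set $B$ of points of $D^*$ with no regular neighbourhood is discrete in $D^*$. Over $D^*\setminus B$, the $H_t$ form a local system of free abelian groups of finite rank, and its monodromy preserves $M_t$. At each $b\in B$ the local monodromy has finite order. It is not the identity: otherwise all branches would extend across $b$, and $b$ would have a regular neighbourhood.

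{\it Step 3: $B$ does not accumulate at $0$.} Fix $t_1\in D^*\setminus(B\cup\Sigma)$. Choose $\kappa>0$ such that the numbers $e^{-\kappa g(t_1)}$, $g\in M_{t_1}$, are distinct; this excludes only countably many values of $\kappa$. For each class $c\in H_t/3H_t$ which meets $M_t$, put
$$s_c(t)=\prod_{g\in M_t\cap c}\big(1-y\,e^{-\kappa g(t)}\big).$$
At $t=t_1$, these finitely many entire functions of $y$ have disjoint non-empty zero sets. Fix $y$ for which their values are distinct. By Proposition \ref{omitted} i), the products converge, and their partial products are bounded in terms of any compact subset of $D$ containing $t$. So the $s_c$ are holomorphic on regular discs. The monodromy permutes them. Hence
$$\delta=\prod_{c\neq c'}(s_c-s_{c'}),$$
the product being over ordered pairs, is single-valued on $D^*\setminus B$ and locally bounded on $D$. It extends holomorphically to $D$, and $\delta(t_1)\neq0$.

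Let $b\in B$, and let $\gamma$ be the local monodromy at $b$, of order $e>1$. By Minkowski's lemma, a non-trivial element of finite order of $GL_m(\Z)$ remains non-trivial modulo $3$. The classes meeting $M_t$ generate $H_t/3H_t$, so $\gamma c\neq c$ for one of them. Now $s_c$ is a bounded holomorphic function of $(t-b)^{1/e}$, and $s_{\gamma c}$ is another determination of it. They have the same limit at $b$, so $\delta(b)=0$. Thus $B$ does not accumulate at $0$. Shrinking $D$, we may assume that $B=\emptyset$.

{\it Step 4: the monodromy around $0$.} We argue in the spirit of Borel's monodromy lemma. Let $\zeta$ range over the upper half-plane, viewed as the universal covering of $D^*$ with deck transformation $\zeta\mapsto\zeta+1$. Every branch $g$ is a holomorphic function of $\zeta$. The operator $Tg(\zeta)=g(\zeta+1)$ is an automorphism of the finitely generated group $H$ spanned by the branches.

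Fix a branch $g$ and a point $\zeta_0$ above $D^*\setminus\Sigma$. Put $h_k=\re g(\zeta_0+k)$ for $k\in\Z$. The positive harmonic function $\re g$ has a Herglotz representation
$$\re g(x+iy)=cy+\int_\R\frac{y\,d\nu(s)}{(x-s)^2+y^2},\qquad c\geq0,\quad \nu\geq0,\quad \int_\R\frac{d\nu(s)}{1+s^2}<\infty .$$
Summing under the integral sign, we obtain
\begin{equation}\label{sum}
\sum_{k\in\Z}\frac{|h_k|}{1+k^2}<\infty .
\end{equation}
The sequence $(h_k)$ also satisfies the linear recurrence given by the characteristic polynomial of $T$. The complex solutions of this recurrence which satisfy \eqref{sum} form a finite-dimensional space, stable under the shift. If this space had an unbounded element, Jordan's decomposition would produce in it either a sequence $(\alpha^k)$ with $|\alpha|\neq1$, or a sequence $((k+c')\alpha^k)$ with $|\alpha|=1$. Neither satisfies \eqref{sum}. So $(h_k)$ is bounded.

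Only finitely many branches have real part below a given bound at $\zeta_0$. Hence $T^eg=g$ for some $e\geq1$. So $g$ is a holomorphic function of $t^{1/e}$ with positive real part, and it extends to $t=0$. Its graph is an irreducible curve in $A$, finite over $D$. Every irreducible component of $A$ contains the graph of a germ of a branch over $D^*$, so it is one of these curves. \fin

\subsection{Proofs of the three theorems.}

We first draw the consequences of the existence of a height over a disc $U$. We use the notation \eqref{level}, and the fact that $\cC^k$ has countably many irreducible components.

\parag{Claim}
\begin{enumerate}[1)]
\item If there is a height over $U$, then for each $k$ either $S_k\cap U$ is countable or $U\setminus S_k$ is discrete in $U$.
\item If the height has values in $\C$, each point of $U$ has a neighbourhood $U'$ over which all irreducible components of the relative divisor space are proper. For each $k$, the set $S_k\cap U'$ is countable or equal to $U'$.
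\end{enumerate}

\parag{Proof} Suppose $S_k\cap U$ is uncountable. By Lemma \ref{curve}, some irreducible component of $\cC^k|_U$ is mapped onto an irreducible component of $A$. Proposition \ref{omitted}, applied to this component, gives 1).

For 2), take $U'$ as in Proposition \ref{finite}. An irreducible closed analytic subset of $\cC|_{U'}$ is mapped properly by $(p,f)$ onto a point or onto a curve proper over $U'$. So it is proper over $U'$, and its image under $p$ is a point or all of $U'$. Apply this to the irreducible components of $\cC|_{U'}$ and of $\cC^k|_{U'}$. \fin

\parag{Proof of Theorem \ref{second}} Combine Proposition \ref{alternative} with part 2) of the Claim. \fin

\parag{Proof of Theorem \ref{first}} By \eqref{ineq} and the upper semi-continuity of $h^{0,1}$, each of i) and ii) implies iii). So assume iii).

Suppose first that $S$ is a disc. The generic value of $q(X_t)$ is $b_1/2$, and no larger value is allowed by \eqref{ineq}. So $2q(X_t)=b_1$ and $P_t=H^1(X,\R)$ for all $t$. By Proposition \ref{rational} there is a height with values in $\C$ near each point. By the Claim and connectedness, each $S_k$ is countable or equal to $S$.

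For general $S$, consider a coordinate ball and a non-empty open subset of it. Every point of the ball lies on a linear disc in the ball which meets that open subset. By the case of a disc and the connectedness of $S$, we deduce first that $2q(X_s)=b_1$ everywhere. We then deduce in the same way that each $S_k$ is equal to $S$ or has empty interior.

Let $a=\min_sa(X_s)$. Then $S_{a+1}=p(\cC^{a+1})$ has empty interior. Decompose $\cC^{a+1}$ into countably many complex manifolds on each of which $p$ has constant rank. All these ranks are less than $\dim S$, and the rank theorem concludes the proof. \fin

\parag{Proof of Theorem \ref{third}} If all closed holomorphic $1$-forms on $X_t$ come from a map $\alpha$ to a torus $T$, then $P_t=\alpha^*H^1(T,\R)$ is defined over $\Q$. There are only countably many rational subspaces, so one of them, $P$, equals $P_t$ for uncountably many $t\in D\setminus J$. By the identity theorem, $F_t\subset P\otimes\C$ for all $t\in D\setminus J$. Comparing dimensions, we get $P_t=P$ on $D\setminus J$.

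By Proposition \ref{rational} there is a height near each point of the connected set $D\setminus J$. By part 1) of the Claim, each $S_k$ is either countable or has a complement with no accumulation point in $D\setminus J$. Take for $a$ the largest $k\geq0$ such that $S_k$ is uncountable, with $S_0=D$.

Finally, let $b_1\leq2$. By \eqref{ineq}, either $q(X_t)=0$, or $q(X_t)=1$ and $b_1=2$. In the second case $V=F_t\oplus\bar F_t$, so the periods of a generator of $F_t$ form a lattice in $\C$, and this form comes from an elliptic curve. If $b_1\leq1$, then $q(X_t)=0$ for all $t$. \fin

\section{Appendix.}

We prove Proposition \ref{example} with Kato's construction [K.78]. In dimension $2$ the phenomenon is that of [F-P.10]. Kato manifolds defined by monomial maps, such as our central fibre, are studied in [I-O-P.19].

Let $\mathbb B$ be the unit ball of $\C^n$. For $|t|<1$ put
$$\phi_t(z)=\tfrac14\big(z_n,\ (z_n+t)z_1,\ \dots,\ (z_n+t)z_{n-1}\big).$$
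Then $|\phi_t(z)|\leq|z|/2$ on $\bar{\mathbb B}$. Let $\beta_t$ be the blow-up of $\C^n$ at $p_t=(-t/4,0,\dots,0)$. In the chart where $\beta_t(v,u)=p_t+(v,vu_1,\dots,vu_{n-1})$, define an open embedding of $\C^n$ by
$$j_t(z)=\big((z_n+t)/4,\ z_1,\dots,z_{n-1}\big).$$
We have $\beta_t\circ j_t=\phi_t$, so $j_t(\bar{\mathbb B})\subset\beta_t^{-1}(\mathbb B)$. Glue the two boundary spheres of $\beta_t^{-1}(\bar{\mathbb B})\setminus j_t(\mathbb B)$ by $j_t\circ\beta_t$. This gives a compact complex manifold $X_t$ with fundamental group $\Z$. All the data are holomorphic in $t$, so the $X_t$ form a family.

By Levi's extension theorem, a meromorphic function near $\partial\mathbb B$ extends to $\mathbb B$. Hence the meromorphic functions on $X_t$ are the meromorphic functions $h$ near $\bar{\mathbb B}$ with $h\circ\phi_t=h$. As $\phi_t$ is dominant and its iterates contract $\bar{\mathbb B}$ to $0$, these are the same as the $\phi_t$-invariant meromorphic germs at $0$.

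\parag{The fibres over $t\neq0$} The $n$-th power of $d\phi_t(0)$ is $4^{-n}t^{n-1}$ times the identity. So $d\phi_t(0)$ is diagonalizable, and its eigenvalues have the same modulus in $(0,1)$. There is no resonance, and by Poincar\'e's theorem $\phi_t$ is linear and diagonal in suitable local coordinates $y_1,\dots,y_n$. The $n-1$ germs $(y_j/y_1)^n$, $j\geq2$, are invariant and algebraically independent. Since $b_1$ is odd, $X_t$ is not Moishezon. Hence $a(X_t)=n-1$.

\parag{The central fibre} Let $\rho>1$ be the positive root of $x^n-x^{n-1}-\dots-x-1$. This polynomial is irreducible over $\Q$ [Br.51]. Put
$$w_{n-j}=\rho^{j+1}-\rho^j-\dots-\rho\qquad(0\leq j\leq n-1),$$
so that $w_n=\rho$ and $w_1=1$. Then $w_n=\rho w_1$, and $w_j+w_n=\rho w_{j+1}$ for $j<n$. These relations show that the $w_j$ are positive. They are linearly independent over $\Q$, because $\rho$ has degree $n$.

Let $v$ be the monomial valuation on meromorphic germs with $v(z_j)=w_j$. The relations above give $v(h\circ\phi_0)=\rho\,v(h)$. So every non-zero invariant germ $h$ has $v(h)=0$. By linear independence of the weights, the numerator and the denominator of $h$ have the same leading monomial. Hence $v(h-c)>0$ for some constant $c$. As $h-c$ is invariant, it is zero. Thus $a(X_0)=0$. \fin

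\newpage

\section{References}

\begin{enumerate}

\item[{[B.75]}] Barlet, D. {\it Espace analytique r\'eduit des cycles analytiques complexes compacts d'un espace analytique complexe de dimension finie}, Lecture Notes in Math. 482, Springer, 1975, pp. 1--158.

\item[{[B.15]}] Barlet, D. {\it Two semi-continuity results for the algebraic dimension of compact complex manifolds}, J. Math. Sci. Univ. Tokyo 22 (2015), pp. 39--54. First version: arXiv:1404.1870.

\item[{[B.17]}] Barlet, D. {\it Gauduchon's form and compactness of the space of divisors}, arXiv:1705.01743.

\item[{[B-M.14]}] Barlet, D. and Magn\'usson, J. {\it Cycles analytiques complexes I}, Cours Sp\'ecialis\'es 22, Soc. Math. France, 2014.

\item[{[Br.51]}] Brauer, A. {\it On algebraic equations with all but one root in the interior of the unit circle}, Math. Nachr. 4 (1951), pp. 250--257.

\item[{[C.82]}] Campana, F. {\it Sur les diviseurs non-polaires d'un espace analytique compact}, J. Reine Angew. Math. 332 (1982), pp. 126--133.

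\item[{[Ch-S.85]}] Cheeger, J. and Simons, J. {\it Differential characters and geometric invariants}, Lecture Notes in Math. 1167, Springer, 1985, pp. 50--80.

\item[{[F-F.79]}] Fischer, G. and Forster, O. {\it Ein Endlichkeitssatz f\"ur Hyperfl\"achen auf kompakten komplexen R\"aumen}, J. Reine Angew. Math. 306 (1979), pp. 88--93.

\item[{[F-P.10]}] Fujiki, A. and Pontecorvo, M. {\it Non-upper-semicontinuity of algebraic dimension for families of compact complex manifolds}, Math. Ann. 348 (2010), pp. 593--599.

\item[{[G.77]}] Gauduchon, P. {\it Le th\'eor\`eme de l'excentricit\'e nulle}, C. R. Acad. Sci. Paris, S\'er. A 285 (1977), pp. 387--390.

\item[{[H-L.83]}] Harvey, R. and Lawson, H. B. {\it An intrinsic characterization of K\"ahler manifolds}, Invent. Math. 74 (1983), pp. 169--198.

\item[{[I-O-P.19]}] Istrati, N., Otiman, A. and Pontecorvo, M. {\it On a class of Kato manifolds}, arXiv:1905.03224.

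\item[{[K.78]}] Kato, Ma. {\it Compact complex manifolds containing ``global'' spherical shells I}, Proc. Int. Symp. Algebraic Geometry (Kyoto, 1977), Kinokuniya, 1978, pp. 45--84.

\item[{[La.99]}] Lamari, A. {\it Courants k\"ahl\'eriens et surfaces compactes}, Ann. Inst. Fourier 49 (1999), pp. 263--285.

\item[{[Le-G.86]}] Lelong, P. and Gruman, L. {\it Entire functions of several complex variables}, Grundlehren 282, Springer, 1986.

\item[{[Li.26]}] Li, M.-L. {\it Smooth limits of compact K\"ahler manifolds with vanishing first Chern class, I}, arXiv:2611.11925.

\item[{[L-S.26]}] Liu, K. and Shen, Y. {\it Families of compact complex manifolds with a K\"ahler fibre}, arXiv:2612.03350.

\item[{[P.10]}] Popovici, D. {\it Limits of Moishezon manifolds under holomorphic deformations}, arXiv:1003.3605.

\item[{[P.13]}] Popovici, D. {\it Deformation limits of projective manifolds: Hodge numbers and strongly Gauduchon metrics}, Invent. Math. 194 (2013), pp. 515--534.

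\item[{[P.19]}] Popovici, D. {\it Adiabatic limit and deformations of complex structures}, arXiv:1901.04087.

\item[{[R.26]}] Rao, S. {\it Upper semicontinuity of algebraic dimension}, arXiv:2407.02022, version available in December 2026.

\item[{[R-T.21]}] Rao, S. and Tsai, I-H. {\it Deformation limit and bimeromorphic embedding of Moishezon manifolds}, Commun. Contemp. Math. 23 (2021); arXiv:1901.10627.

\item[{[S.07]}] Schweitzer, M. {\it Autour de la cohomologie de Bott--Chern}, arXiv:0709.3528.

\item[{[U.75]}] Ueno, K. {\it Classification theory of algebraic varieties and compact complex spaces}, Lecture Notes in Math. 439, Springer, 1975.

\end{enumerate}

\end{document}
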